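\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,a4}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\esc}{{\rm esc}}
\newcommand{\LL}{{\cal L}}

\title{Finding cycles of polynomial length in Hamiltonian graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a polynomial-time algorithm that finds a cycle of length at least $n^c$ in every
Hamiltonian $n$-vertex graph, where $c>0$ is an absolute constant.
The best previous guarantee was $n^{\Omega(1/\log\log n)}$.
The algorithm is obtained by showing that, in every such graph, one can efficiently find
a subdivision of a $3$-cyclable graph with bounded maximum degree and at least $n^{1/14}$ vertices.
\end{abstract}

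\section{Introduction}

Finding a Hamilton cycle is NP-hard even when the input graph is promised to have one,
and there are two basic ways of settling for less.
If vertices may be repeated, we arrive at the graphic Travelling Salesperson Problem (TSP).
If vertices may be omitted, we arrive at the Longest Cycle Problem.
The first relaxation is fairly well understood.
Seb\H{o} and Vygen~\cite{SV} gave a $7/5$-approximation algorithm,
which was recently improved by Gupta, Sohrabi and Tun\c{c}el~\cite{GST}.
For cubic graphs, Dvo\v r\'ak, Kr\'al' and Mohar~\cite{DKM} obtained the factor $9/7$,
and Wigal, Yoo and Yu~\cite{WYY} obtained $5/4$ by proving a conjecture from~\cite{DKM}.
This paper deals with the second relaxation, where even the order of magnitude
of the best achievable guarantee is unknown.

The early algorithms for Hamiltonian $n$-vertex graphs, such as those of
Karger, Motwani and Ramkumar~\cite{KMR} and of Vishwanathan~\cite{Vis}, find paths of polylogarithmic length.
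Bj\"orklund and Husfeldt~\cite{BH} obtained superlogarithmic guarantees in general graphs.
Gabow~\cite{Gab} was the first to go beyond polylogarithmic length, and
the algorithm of Gabow and Nie~\cite{GN} finds a cycle of length $\exp(\Omega(\sqrt{\log L}))$
in a graph whose longest cycle has length $L$.

Polynomial guarantees have been known when the degrees are bounded.
Feder, Motwani and Subi~\cite{FMS} gave one for graphs of maximum degree three,
and Chen, Gao, Yu and Zang~\cite{CGYZ} for $3$-connected graphs of bounded degree;
see~\cite{LYZ} for the best published exponent for $3$-connected cubic graphs.
Feder and Motwani~\cite{FM} found a cycle of length $L^{\Omega(1/\log d)}$ in graphs of maximum degree $d$,
and they derived the guarantee $n^{\Omega(1/\log\log n)}$ for all Hamiltonian graphs.
To our knowledge, this bound has stood since 2005.
Segal and Verstraete~\cite{SeV} have recently shown that $15$-tough graphs contain cycles of polynomial length,
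but a Hamiltonian graph need only be $1$-tough.

We obtain a polynomial guarantee with no restriction on the degrees.
A graph is \emph{$3$-cyclable} if any three of its vertices lie on a common cycle.

\begin{theorem}\label{thm-main}
There exist a constant $d$ and a polynomial-time algorithm that, given a Hamiltonian $n$-vertex graph,
outputs a subgraph that is a subdivision of a $3$-cyclable graph
with at least $n^{1/14}$ vertices and maximum degree at most $d$.
\end{theorem}

\begin{theorem}\label{thm-alg}
There exist a constant $c>0$ and a polynomial-time algorithm that, given a Hamiltonian $n$-vertex graph,
outputs a cycle of length at least $n^c$.
\end{theorem}

Both algorithms are deterministic.
By adding a universal vertex, we also get a path of polynomial length in every graph with a Hamilton path.
The constant $c$ given by our proof is very small, and we make no effort to increase it.
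On the hardness side, Bazgan, Santha and Tuza~\cite{BST} showed that a cycle of linear length
cannot be found efficiently even in cubic Hamiltonian graphs unless ${\rm P}={\rm NP}$.
Under the same assumption, Bj\"orklund, Husfeldt and Khanna~\cite{BHK} showed that
no guarantee of the form $n^c$ is possible in Hamiltonian digraphs.
Theorem~\ref{thm-alg} thus separates the undirected problem from the directed one.

The use of $3$-cyclability as a tractable substitute for Hamiltonicity comes from~\cite{FMS,FM},
and Theorem~\ref{thm-alg} follows by combining Theorem~\ref{thm-main} with the algorithm from~\cite{FM}.
Our contribution is to reach a constant degree.
We start with a $2$-connected spanning subgraph of bounded degree.
Such a graph can have only logarithmic cycles because of nested $\theta$-shaped configurations of $2$-cuts,
which resemble the extremal examples for the graphic TSP in~\cite{DKM,WYY}.
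A Hamilton cycle of the input graph breaks all these configurations,
so they can be broken fractionally by a linear program.
Independent random rounding of this program would lose a logarithmic factor in the degrees.
We avoid the loss by keeping track of only $\sqrt n$ carefully chosen vertices.
The $2$-cuts relevant to these vertices can be handled by a bounded number of laminar families,
to which iterative rounding applies.
After one more pruning step, the remaining configurations are broken by edges
chosen in nearly disjoint parts of the graph.

In Section~\ref{sec-lb}, we explain why the subtour relaxation of the TSP cannot replace our linear program.
Our proof uses in an essential way that the hidden cycle is spanning, and it leaves the following open.

\begin{conjecture}
There exist a constant $c>0$ and a polynomial-time algorithm that finds a cycle of length at least $L^c$
in every graph with a cycle of length $L$.
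\end{conjecture}

\section{Preliminaries}\label{sec-prelim}

This section collects the notation and the known results that we need.
Graphs are simple unless stated otherwise.
For a set $X$ of vertices of a graph $H$, we write $N_H(X)$ for the set of vertices outside $X$ with a neighbor in $X$.
An \emph{edge-cut} is the set of all edges between the two parts of a partition of the vertex set.
A family of sets is \emph{laminar} if any two of its members are disjoint or nested.

The following is a special case of the main result of Feder and Motwani.

\begin{theorem}[\cite{FM}]\label{thm-fm}
For every $d$, there exist $\gamma>0$ and a polynomial-time algorithm that finds a cycle of length at least $k^\gamma$
in every $3$-cyclable graph with $k\ge3$ vertices and maximum degree at most $d$.
\end{theorem}

The next lemma combines classical results of Dirac~\cite{Dir} and Lov\'asz~\cite{Lov}; see also~\cite{WM}.

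\begin{lemma}\label{lemma-three}
Let $R$ be a $3$-connected graph and let $Z\subseteq V(R)\cup E(R)$ have at most three elements.
Then $R$ has a cycle containing $Z$, unless $Z$ consists of three edges that have a common end or form an edge-cut.
\end{lemma}

A \emph{two-terminal graph} is a graph with two distinguished vertices, its \emph{poles},
that is a single edge between the poles or becomes $2$-connected when an edge between the poles is added.
A path joining the poles is a \emph{traversal}.
Every vertex and every edge of a two-terminal graph lies on a traversal.

We use the decomposition of two-terminal graphs into $3$-connected components,
which can be computed in linear time~\cite{HT,DT}.
It is a rooted tree in which every node $\mu$ represents a two-terminal subgraph.
The root represents the whole graph and the leaves represent its edges.
The subgraph of a non-leaf node is obtained from its \emph{skeleton}
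by replacing the edges with the subgraphs of the children.
We identify the children with these edges.
There are three kinds of non-leaf nodes.
\begin{itemize}
\item The skeleton of a \emph{series} node is a path with at least two edges between the poles.
\item The skeleton of a \emph{parallel} node consists of at least two parallel edges between the poles.
\item The skeleton of a \emph{rigid} node $\mu$ becomes a simple $3$-connected graph $R_\mu$
      when a new edge $e_\mu$ is added between the poles.
\end{itemize}
No child of a series node is series, and no child of a parallel node is parallel.
The \emph{interior} $I_\mu$ of a node $\mu$ is the vertex set of its subgraph without the poles.
It is the disjoint union of the interiors of the children and of the set of the non-pole vertices of the skeleton,
which we call the \emph{own} vertices of $\mu$.

We now fix the setting for Sections~\ref{sec-redu} and~\ref{sec-proof}.
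Let $G_0$ be the input graph, let $n$ be its number of vertices, and let $st$ be an edge of a Hamilton cycle of $G_0$.
The algorithm tries all choices of $st$ and abandons those for which some step fails.
Let $G$ be obtained from $G_0$ by subdividing $st$ with a new vertex $r$, and let $V=V(G)$.
The graph $G$ is Hamiltonian.
If $H$ is a $2$-connected spanning subgraph of $G$, then $H-r$ is a two-terminal graph with poles $s$ and $t$.
We call its decomposition the \emph{decomposition of $H$}.

A \emph{pocket} of $H$ is a non-empty set $X$ with $|N_H(X)|=2$ and $r\notin X\cup N_H(X)$.
Every non-empty interior of a node is a pocket.
The standard description of the $2$-cuts in terms of the decomposition~\cite{DT} gives the following.

\begin{observation}\label{obs-pockets}
Every pocket of $H$ is the interior of a rigid node,
a union of interiors of children of a parallel node,
or the interior of the two-terminal graph formed by several consecutive children of a series node.
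\end{observation}

Given a spanning subgraph $H$ of $G$, an edge of $G$ \emph{escapes} a set $X$
if it has one end in $X$ and the other outside $X\cup N_H(X)$.
We write $\esc(X)$ for the set of such edges; the graph $H$ will be clear from the context.
Each edge $va$ of $G$ gives two \emph{arcs} $(v,a)$ and $(a,v)$.
The arc $(v,a)$ escapes $X$ if $v\in X$ and $a\notin X\cup N_H(X)$.

\begin{observation}\label{obs-mono}
Let $H\subseteq H'$ be $2$-connected spanning subgraphs of $G$.
Every pocket $X$ of $H'$ is a pocket of $H$ with $N_H(X)=N_{H'}(X)$, and no edge of $H'$ escapes it.
\end{observation}

\begin{proof}
We have $N_H(X)\subseteq N_{H'}(X)$, and $|N_H(X)|\ge2$ since $N_H(X)$ separates $X$ from $r$ in $H$.
\end{proof}

Finally, a \emph{weighting} is a function $x$ from $E(G)$ to the non-negative reals
such that the edges at each vertex have total weight at most two.
We write $x(F)$ for the total weight of a set $F$ of edges, and an arc has the weight of its edge.
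The characteristic vector of a Hamilton cycle is a weighting.

\section{Reductions}\label{sec-redu}

In this section, we construct spanning subgraphs $H_1\subseteq H_2$ of $G$ with bounded degrees,
a set $U$ of vertices, and a weighting $x$.
The goal is that only a small weight escapes each pocket of $H_2$ that meets $U$.

\subsection{Laminar families}

Our rounding tool is a variant of the iterative method of Jain~\cite{Jain} and of
Lau, Naor, Salavatipour and Singh~\cite{LNSS}.
Related results for vertex cuts were obtained by Fukunaga, Nutov and Ravi~\cite{FNR}.
We include a proof of the form that we need.

\begin{lemma}\label{lemma-round}
For all $\Delta$ and $\eta>0$, there exists $D$ with the following property.
Let $H$ be a spanning subgraph of $G$ with maximum degree at most $\Delta$,
let $x$ be a weighting, let $\cal A$ be a set of arcs, and let $\LL$ be a laminar family of subsets of $V$.
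Suppose that each $X\in\LL$ is escaped by arcs of $\cal A$ of total weight at least $\eta$.
Then we can find in polynomial time a set $F\subseteq{\cal A}$ such that each $X\in\LL$ is escaped by an arc of $F$
and each vertex is incident with at most $D$ arcs of $F$.
\end{lemma}

\begin{proof}
We discard the arcs that escape no member of $\LL$.
We then move the heads of the other arcs so that escaping a set becomes the same as leaving it.
Consider an arc $(v,a)$.
The members of $\LL$ containing $v$ form a chain, and those that the arc escapes form an initial segment of the chain.
If this segment is the whole chain, let $a'=a$.
Otherwise, let $Y$ be the smallest member of the chain that is not escaped,
and choose $a'\in Y$ equal to $a$ or adjacent to $a$ in $H$.
In both cases, the arc escapes a member $X$ of the chain if and only if $a'\notin X$.
We replace $(v,a)$ with $(v,a')$, keeping parallel arcs.
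The new arcs at any vertex have total weight at most $2\Delta+4$.

Let $b=(2\Delta+4)/\eta$.
Initially, set $F=\emptyset$, $W=V$, and $b_u=b$ for all $u\in V$.
Consider the following constraints on non-negative values $y$ assigned to the remaining arcs:
the arcs leaving each $X\in\LL$ have total value at least one,
and the arcs incident with each $u\in W$ have total value at most $b_u$.
The vector $x/\eta$ satisfies them.
While $\LL\ne\emptyset$, we find an extreme solution $y$ and perform one of the following steps,
each of which preserves feasibility.
\begin{itemize}
\item If an arc has value zero, delete it.
\item If an arc $e$ has value at least $1/6$, move it to $F$, remove from $\LL$ the sets that it leaves,
      and decrease $b_u$ by $y_e$ at both of its ends.
\item If $u\in W$ is incident with at most six remaining arcs, remove $u$ from $W$.
\end{itemize}
At the end, each vertex is incident with at most $6b+6$ arcs of $F$.
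After the original heads are restored, it is incident with at most $D=(\Delta+1)(6b+6)$ of them.

Suppose that none of the steps applies, and let $m>0$ be the number of remaining arcs.
Since $y$ is extreme and positive, there are $\LL'\subseteq\LL$ and $W'\subseteq W$ with $|\LL'|+|W'|=m$
whose constraints are tight and linearly independent.
Each vertex of $W'$ is incident with at least seven arcs.
Hence $2m\ge7|W'|$, and so $\LL'\ne\emptyset$.

View $\LL'$ as a forest ordered by inclusion,
and assign each vertex to the smallest member of $\LL'$ containing it, if there is one.
For $X\in\LL'$, let $q(X)$ be the number of ends of arcs at the vertices assigned to $X$,
and let $w(X)$ be the number of vertices of $W'$ assigned to $X$.
We always have $q(X)\ge7w(X)$.
If $X$ has no child, then at least seven arcs leave it, so $q(X)\ge7$ and thus $q(X)\ge2w(X)+4$.
If $X$ has a single child $X'$, then the sets of arcs leaving $X$ and $X'$ are distinct and have the same value,
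so they differ in at least two arcs.
Each of these arcs has an end in $X\setminus X'$, so $q(X)\ge2$ and thus $q(X)\ge2w(X)+2$.
Fewer members of $\LL'$ have at least two children than have no child.
Counting the ends of the arcs therefore gives $2m>2|W'|+2|\LL'|$, a contradiction.
\end{proof}

\subsection{A 2-connected subgraph}

\begin{lemma}\label{lemma-h1}
We can find in polynomial time a $2$-connected spanning subgraph $H_1$ of $G$
whose maximum degree is at most an absolute constant $\Delta_1$.
\end{lemma}

\begin{proof}
Since $G$ has a Hamilton path, the algorithm of F\"urer and Raghavachari~\cite{FR}
finds a spanning tree $T$ with maximum degree at most three.
Root $T$ arbitrarily, and give the children of each vertex distinct labels from $\{1,2,3\}$.
For a non-empty set $J\subseteq\{1,2,3\}$ and a vertex $v$ having children with all the labels in $J$,
let $X_{v,J}$ be the union of the vertex sets of the subtrees rooted at these children.
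Let $\LL_J$ consist of the sets $X_{v,J}$ with $X_{v,J}\cup\{v\}\ne V$.
Each family $\LL_J$ is laminar.

We have $N_T(X_{v,J})=\{v\}$, so a Hamilton cycle contains an edge escaping each member of each $\LL_J$.
By linear programming, we find a weighting that gives weight at least one to the edges escaping each of these sets.
Apply Lemma~\ref{lemma-round} to each of the seven families,
and let $H_1$ be obtained from $T$ by adding the edges of all the selected arcs.
If $H_1-v$ were disconnected, then one of its components would be a member $X_{v,J}$ of some $\LL_J$.
This is impossible since an edge of $H_1$ escapes $X_{v,J}$.
\end{proof}

We next choose the set $U$.
Working from the leaves of the decomposition of $H_1$ upwards,
we define a set $U_\mu\subseteq I_\mu$ for each node $\mu$.
\begin{itemize}
\item If $\mu$ is a leaf, then $U_\mu=\emptyset$.
\item If $\mu$ is parallel or rigid, then $U_\mu$ consists of the own vertices of $\mu$
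      and of the sets $U_\nu$ for all its children $\nu$.
\item If $\mu$ is series, let $v_0v_1\ldots v_m$ be its skeleton.
      If all its children are leaves, then $U_\mu=\{v_1\}$.
      Otherwise, $U_\mu=U_\nu$ for a child $\nu$ with $|U_\nu|$ maximum.
\end{itemize}
The set $U_\mu$ is non-empty for every non-leaf node.
Let $U$ be the set assigned to the root.

\begin{lemma}\label{lemma-u}
Either $|U|\ge\sqrt{n-1}$, or we can find in polynomial time a cycle of $G_0$ of length at least $\sqrt n$.
\end{lemma}

\begin{proof}
We construct a traversal of each node $\mu$, and denote its length by $p_\mu$.
For a series node, we concatenate the traversals of the children.
For a parallel or rigid node, we extend the longest of the traversals of the children.
Let $u_\mu=\max\{1,|U_\mu|\}$.
We show by induction that $p_\mu u_\mu\ge|I_\mu|+1$, which is clear for the leaves.

If $\mu$ is series, then $p_\mu u_\mu\ge\sum_\nu p_\nu u_\nu\ge\sum_\nu(|I_\nu|+1)=|I_\mu|+1$,
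where $\nu$ ranges over the children.
Otherwise, let $o$ be the number of own vertices of $\mu$.
Since $p_\mu\ge2$, we get
$$p_\mu u_\mu\ge2o+\sum_\nu(|I_\nu|+1),$$
where $\nu$ now ranges over the non-leaf children.
The right side is at least $|I_\mu|+1$, since $\mu$ has an own vertex or a non-leaf child.

The interior of the root has $n-2$ vertices.
So, if $|U|<\sqrt{n-1}$, then the traversal of the root has length more than $\sqrt{n-1}$,
and it forms the required cycle together with the edge $st$.
\end{proof}

\subsection{The linear program}

From now on, neighborhoods and escaping edges are taken with respect to $H_1$, and we write $N$ for $N_{H_1}$.
For a pocket $X$ of $H_1$, let $X^*=V\setminus(X\cup N(X))$.
Since $H_1$ is $2$-connected, we have $N(X^*)=N(X)$ and $\esc(X^*)=\esc(X)$.
A \emph{side} is a pocket $X$ of $H_1$ or a set of the form $X^*$.

Consider three pairwise disjoint sides $X_1$, $X_2$ and $X_3$.
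They form a \emph{claw} if $N(X_1)$, $N(X_2)$ and $N(X_3)$ have a common vertex.
They form a \emph{$\theta$-configuration} together with a partition of the remaining vertices into sets $A$ and $B$ if
\begin{itemize}
\item each set $N(X_i)$ has one vertex in $A$ and one in $B$, and
\item each edge of $H_1$ between $A$ and $B$ joins the two vertices of some $N(X_i)$.
\end{itemize}
A \emph{bypass} of the $\theta$-configuration is an edge of $G$ between $A$ and $B$
that does not join the two vertices of any $N(X_i)$.
These two structures correspond to the obstructions to $3$-cyclability found by Watkins and Mesner~\cite{WM}.

\begin{lemma}\label{lemma-lp}
We can find in polynomial time a weighting $x$ such that
\begin{equation}\label{eq-claw}
\sum_{i=1}^3x(\esc(X_i))\ge1
\end{equation}
for every claw, and
\begin{equation}\label{eq-theta}
x(Z)+\sum_{i=1}^3x(\esc(X_i))\ge1
\end{equation}
for every $\theta$-configuration, where $Z$ is the set of its bypasses.
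\end{lemma}

\begin{proof}
We first check that the constraints can be listed in polynomial time.
Each pocket is a union of some of the at most $\Delta_1$ components obtained by deleting two vertices from $H_1$,
so there are $O(n^2)$ sides.
Given $X_1$, $X_2$ and $X_3$, delete these sets from $H_1$,
together with the edges joining the two vertices of some $N(X_i)$.
Each remaining component contains a vertex of some $N(X_i)$, so there are at most six of them.
The sets $A$ and $B$ are unions of these components.

It remains to show that the characteristic vector of a Hamilton cycle $C$ is feasible.
Suppose that no edge of $C$ escapes any of $X_1$, $X_2$ and $X_3$.
Since $X_i\cup N(X_i)\ne V$, the cycle $C$ contains a path with interior $X_i$ between the two vertices of $N(X_i)$,
and it does not contain an edge joining these two vertices.
In a claw, the common vertex would be incident with three edges of $C$, which is impossible.
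In a $\theta$-configuration, each of the three paths joins $A$ to $B$.
Since $C$ passes between $A$ and $B$ an even number of times, it also contains an edge between $A$ and $B$,
and this edge is a bypass.
\end{proof}

We fix the weighting $x$ from Lemma~\ref{lemma-lp}.

\subsection{Pockets with large escaping weight}

Call a pocket $X$ of $H_1$ \emph{heavy} if $x(\esc(X))\ge1/6$.
The pockets coming from a single series node cross each other like the intervals of a path,
so Lemma~\ref{lemma-round} does not apply to them directly.
The choice of $U$ allows us to get around this.

\begin{lemma}\label{lemma-h2}
We can find in polynomial time a spanning subgraph $H_2\supseteq H_1$ of $G$,
with maximum degree at most an absolute constant $\Delta_2$,
such that $x(\esc(X))<1/6$ for every pocket $X$ of $H_2$ that meets $U$.
\end{lemma}

\begin{proof}
By Observation~\ref{obs-mono}, it is enough to add to $H_1$ an edge escaping each heavy pocket of $H_1$ that meets $U$.
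We do so by a bounded number of applications of Lemma~\ref{lemma-round} with $H=H_1$ and $\eta=1/24$.
We go through the three kinds of pockets from Observation~\ref{obs-pockets}.

The heavy interiors of rigid nodes form a laminar family.
Next, give the children of each parallel node distinct labels from $\{1,\ldots,\Delta_1\}$.
For a set $J$ of labels, take at each parallel node the union of the interiors of the children with labels in $J$.
The heavy pockets among these unions form a laminar family.
Hence, $2^{\Delta_1}+1$ applications of Lemma~\ref{lemma-round} deal with the first two kinds of pockets.

Call a series node $\mu$ \emph{active} if $I_\mu$ meets $U$; in this case $I_\mu\cap U=U_\mu$.
Let $v_0\ldots v_m$ be the skeleton of an active node $\mu$.
For $i<j$, let $X_{ij}$ be the interior of the two-terminal graph formed by the children between $v_i$ and $v_j$.
If $U_\mu$ was inherited from a child, let $v_\alpha$ and $v_\beta$ be the poles of that child, where $\beta=\alpha+1$.
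If $U_\mu=\{v_1\}$, let $\alpha=0$ and $\beta=2$.
The set $X_{ij}$ meets $U$ if and only if $i\le\alpha$ and $j\ge\beta$,
and we consider only such pairs $(i,j)$.

The interior of every active proper descendant of $\mu$ lies in $X_{\alpha\beta}$.
Consequently, if we select at each active node some sets $X_{ij}$ that form a chain under inclusion,
then all the selected sets together form a laminar family.
Two applications of Lemma~\ref{lemma-round} therefore deal with the heavy pockets with $i=0$ and with those with $j=m$.
It remains to consider the pairs with
\begin{equation}\label{eq-grid}
1\le i\le\alpha\quad\mbox{and}\quad\beta\le j\le m-1.
\end{equation}

The \emph{left part} of $\mu$ consists of the vertices other than $v_0$ in the children between $v_0$ and $v_\alpha$.
Its \emph{right part} consists of the vertices other than $v_m$ in the children between $v_\beta$ and $v_m$.
These two parts partition $I_\mu\setminus X_{\alpha\beta}$,
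so the left and right parts of all the active nodes are pairwise disjoint.
Color the vertices in the left parts red and all the other vertices blue.
Within the range (\ref{eq-grid}), a change of $i$ alters the sets $X_{ij}$ and $X_{ij}\cup N(X_{ij})$ only in red vertices,
and a change of $j$ alters them only in blue vertices.

Split the arcs into four classes according to the colors of their tails and heads.
Fix a class $\cal A$, and let $E_{ij}$ be the set of arcs of $\cal A$ escaping $X_{ij}$.
Call a pair $(i,j)$ satisfying (\ref{eq-grid}) \emph{large} if $E_{ij}$ has weight at least $1/24$.
If $X_{ij}$ is heavy, then $(i,j)$ is large for at least one of the four classes.
At each active node, we select some large pairs so that their sets $X_{ij}$ form a chain and,
for every large pair $(i,j)$, there is a selected pair $(i',j')$ with $E_{i'j'}\subseteq E_{ij}$.
\begin{itemize}
\item If the tails and the heads are red, then $E_{ij}$ does not depend on $j$.
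      We select the large pairs with $j=\beta$.
\item If the tails and the heads are blue, then $E_{ij}$ does not depend on $i$.
      We select the large pairs with $i=\alpha$.
\item If the tails are red and the heads are blue, then $E_{ij}$ can only shrink when $i$ or $j$ increases.
      We select the large pairs that are maximal in the coordinatewise order.
      Any two of them can be written as $(i,j)$ and $(i',j')$ with $i<i'$ and $j>j'$,
      and then $X_{i'j'}\subseteq X_{ij}$.
\item If the tails are blue and the heads are red, then $E_{ij}$ can only shrink when $i$ or $j$ decreases.
      We select the minimal large pairs, which give a chain for the same reason.
\end{itemize}
Lemma~\ref{lemma-round}, applied to $\cal A$ and to the sets selected at all the active nodes,
gives an arc in $E_{ij}$ for every large pair $(i,j)$.
Doing this for each of the four classes completes the construction of $H_2$.
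\end{proof}

\section{Main result}\label{sec-proof}

Throughout this section, all nodes are nodes of the decomposition of $H_2$.
The \emph{size} of a node $\mu$ is $w(\mu)=|I_\mu\cap U|$, and $\mu$ is \emph{positive} if $w(\mu)>0$.
If $\mu$ is positive, then $I_\mu$ and $I_\mu^*$ are sides by Observation~\ref{obs-mono},
and the edges escaping each of them have weight less than $1/6$ by Lemma~\ref{lemma-h2}.

Suppose that $\mu$ is rigid and that $h$ and $f$ are positive children such that $\{e_\mu,h,f\}$ is an edge-cut of $R_\mu$.
Extend each of the two parts of this cut by the interiors of the children with both poles in that part.
The resulting sets $A$ and $B$ form a $\theta$-configuration with the sides $I_\mu^*$, $I_h$ and $I_f$.
We refer to its bypasses as the \emph{bypasses of the cut}.

\begin{lemma}\label{lemma-struct}
The following holds for every positive node $\mu$.
\begin{itemize}
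\item[(a)] If $\mu$ is parallel, then it has exactly one positive child.
\item[(b)] If $\mu$ is rigid, then no three of the edges $e_\mu$ and the positive children have a common end in $R_\mu$.
\item[(c)] If $\mu$ is rigid and $e_\mu$ forms an edge-cut of $R_\mu$ with two positive children,
           then the bypasses of this cut have total weight more than $1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
A positive parallel node has a positive child since it has no own vertices.
If (a) or (b) failed, then three sets among $I_\mu^*$ and the interiors of the positive children would form a claw
violating (\ref{eq-claw}).
Part (c) follows from (\ref{eq-theta}).
\end{proof}

We now decide which positive children of a positive node $\mu$ are \emph{kept}.
If $\mu$ is series or parallel, all of them are kept.
For rigid nodes, we use the next lemma.

\begin{lemma}\label{lemma-keep}
Let $\mu$ be a rigid node with a positive child, let $h$ be a child of maximum size, and let $\rho=w(\mu)-w(h)$.
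We can find in polynomial time one of the following:
\begin{itemize}
\item[(a)] a positive child $f$ with $w(f)\ge\rho/7$ such that $\{e_\mu,h,f\}$ is an edge-cut of $R_\mu$ with three edges, or
\item[(b)] a set $K$ of positive children other than $h$ such that no three edges of $K\cup\{e_\mu,h\}$ form an edge-cut of $R_\mu$,
           and the total size of $K$ plus the number of own vertices of $\mu$ in $U$ is at least $\rho/7$.
\end{itemize}
\end{lemma}

\begin{proof}
The graph $R_\mu$ is $3$-edge-connected, and the symmetric difference of two distinct edge-cuts is an edge-cut.
Hence, any two edges lie in at most one edge-cut with three edges.
In particular, at most one child $f$ forms such a cut with $e_\mu$ and $h$.
If $f$ exists, is positive and satisfies $w(f)\ge\rho/7$, then (a) holds.
Otherwise, let $\cal C$ be the set of the positive children other than $h$ and $f$.
The total size of $\cal C$ plus the number of own vertices in $U$ is at least $6\rho/7$.

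As observed by Jaeger~\cite{Jae}, a $3$-edge-connected graph has three spanning trees with no edge common to all of them;
they are obtained by packing three spanning trees in the graph with all edges doubled.
Split $\cal C$ into three classes so that the $i$-th class avoids the $i$-th tree.
No class contains an edge-cut.
Next, join two members of $\cal C$ if they form an edge-cut together with $e_\mu$ or together with $h$.
The resulting graph is a union of two matchings, and so it is bipartite.
Intersecting the three classes with the two parts of a bipartition gives six classes.
None of them contains three edges forming a cut even after $e_\mu$ and $h$ are added.
The class of the largest total size can be taken as $K$.
\end{proof}

In case (a), we keep $h$ and $f$, and we say that $\mu$ is \emph{special}.
In case (b), we keep $h$ and the children in $K$.
The root is \emph{used}, and so is every kept child of a used node.

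\begin{lemma}\label{lemma-bypass}
We can choose in polynomial time a bypass $g_\mu$ of the cut $\{e_\mu,h,f\}$ for every used special node $\mu$
so that each vertex is incident with at most eight of the chosen edges.
\end{lemma}

\begin{proof}
For a used special node $\mu$, let $Y_\mu=I_\mu\setminus(I_h\cup I_f)$.
The interior of every used proper descendant of $\mu$ lies in $I_h\cup I_f$,
so the sets $Y_\mu$ are pairwise disjoint.
Each end of a bypass at $\mu$ is in $Y_\mu$ or is a pole of $\mu$, and no bypass joins the two poles.

If some bypass has both ends in $Y_\mu$, we choose it.
Otherwise, Lemma~\ref{lemma-struct}(c) gives a pole $a$ of $\mu$ such that
the bypasses between $a$ and $Y_\mu$ have total weight more than $1/4$, and we choose one of them.
Since the sets $Y_\mu$ are disjoint and the edges at a vertex have total weight at most two,
each vertex plays the role of $a$ at most seven times.
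It also belongs to at most one of the sets $Y_\mu$.
\end{proof}

Let $H_3$ be obtained from $H_2$ by adding the edges $g_\mu$.
Its maximum degree is at most $d=\Delta_2+8$.
We say that a two-terminal graph $M$ is \emph{good} if
\begin{itemize}
\item[(G1)] any two vertices of $M$ lie on a common traversal, and
\item[(G2)] any three vertices of $M$ lie on a common cycle after an edge between the poles is added.
\end{itemize}

\begin{lemma}\label{lemma-good}
For every used node $\mu$, we can construct in polynomial time a good two-terminal graph $M_\mu$
with the same poles as $\mu$ and with at least $w(\mu)^{1/7}$ non-pole vertices,
together with a subdivision of $M_\mu$ in $H_3$ that has these poles and otherwise uses only vertices of $I_\mu$.
\end{lemma}

\begin{proof}
We proceed from the leaves upwards.
If $\mu$ is parallel, let $M_\mu=M_\nu$ for its unique positive child $\nu$.
If $\mu$ is series, or rigid but not special, let $M_\mu$ be obtained from the skeleton of $\mu$
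by replacing each kept child $\nu$ with $M_\nu$.
The other children remain single edges, and they are represented in $H_3$ by their traversals.

Suppose that $\mu$ is special.
If an end of $g_\mu$ lies in the interior of a child, subdivide that edge of $R_\mu$ with this end.
Then add the edge $g_\mu$, and let $R^+$ be the resulting graph.
The edge $g_\mu$ joins the two parts of the cut $\{e_\mu,h,f\}$ and is not parallel to any of its three edges.
Hence, its ends do not lie on a common edge of $R_\mu$, and $R^+$ is $3$-connected.
The edges $e_\mu$, $h$ and $f$ do not form an edge-cut of $R^+$, and they have no common end by Lemma~\ref{lemma-struct}(b).
By Lemma~\ref{lemma-three}, the graph $R^+-e_\mu$ has a path between the poles of $\mu$ that contains $h$ and $f$.
Let $M_\mu$ be obtained from this path by replacing $h$ and $f$ with $M_h$ and $M_f$.
To represent $M_\mu$ in $H_3$, we use traversals of the other children,
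choosing a traversal through the end of $g_\mu$ in each child that was subdivided.

We next check that $M_\mu$ is good, which is clear if $\mu$ is parallel.
Suppose first that three given vertices are all non-pole vertices of a single graph $M_\nu$.
Apply (G2) to $M_\nu$.
If the cycle uses the added edge, replace it with a path through the rest of $M_\mu$ and the edge added between the poles of $\mu$.
This gives (G2) for such triples.
In all the other instances of (G1) and (G2), each graph $M_\nu$ contains at most two of the given vertices as non-pole vertices,
and it has a traversal through them by (G1).
If $\mu$ is series or special, we concatenate these traversals along the path from which $M_\mu$ was built.
If $\mu$ is rigid and not special, represent each given vertex by itself if it lies in $R_\mu$,
and otherwise by the kept child containing it.
For (G1), add $e_\mu$ to the set of representatives.
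We get at most three vertices and edges of $R_\mu$.
By Lemmas~\ref{lemma-three}, \ref{lemma-struct}(b) and~\ref{lemma-keep}(b), they lie on a cycle of $R_\mu$.
Expanding the kept children on this cycle by suitable traversals gives (G1) and (G2).

It remains to count the non-pole vertices of $M_\mu$.
The bound is immediate if $\mu$ is parallel, or if $\mu$ is rigid and has no positive child.
If $\mu$ is series, it follows from the subadditivity of the function $z\mapsto z^{1/7}$.
In the remaining case, let $h$ and $\rho$ be as in Lemma~\ref{lemma-keep}.
The graph $M_h$ contributes at least $w(h)^{1/7}$ vertices.
Every other kept child $\nu$ contributes at least $w(\nu)^{1/7}\ge w(\nu)\,w(h)^{-6/7}$ vertices.
If $\mu$ is not special, each own vertex contributes $1\ge w(h)^{-6/7}$.
In both cases of Lemma~\ref{lemma-keep}, the total is at least
$$w(h)^{1/7}+\frac{\rho}{7}\,w(h)^{-6/7}\ge(w(h)+\rho)^{1/7}=w(\mu)^{1/7},$$
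where the inequality follows from concavity.
\end{proof}

We can now prove both theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Construct $H_1$ and $U$.
If Lemma~\ref{lemma-u} gives a cycle of length at least $\sqrt n$, we output it,
since a cycle is $3$-cyclable and has maximum degree two.
Otherwise, $|U|\ge\sqrt{n-1}$, and we construct $x$, $H_2$ and $H_3$.
The root $\mu$ of the decomposition of $H_2$ has poles $s$ and $t$ and size $|U|$.
Let $M$ be obtained from the graph $M_\mu$ of Lemma~\ref{lemma-good} by adding the edge $st$.
The graph $M$ is $3$-cyclable by (G2), and it has at least $(n-1)^{1/14}+2\ge n^{1/14}$ vertices.
We have a subdivision of $M$ in the graph obtained from $H_3$ by suppressing $r$.
This is a subgraph of $G_0$ with maximum degree at most $d$, so the maximum degree of $M$ is also at most $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-alg}]
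Apply Theorem~\ref{thm-fm} to the $3$-cyclable graph given by Theorem~\ref{thm-main}.
We get a cycle of length at least $n^{\gamma/14}$, where $\gamma>0$ depends only on the absolute constant $d$.
The corresponding cycle of the subdivision is a cycle of the input graph, and it is at least as long.
\end{proof}

\section{Lower bounds}\label{sec-lb}

We close by showing that the constraints (\ref{eq-theta}), which express a parity condition,
cannot be replaced by those of the subtour relaxation of the TSP.
Call a graph \emph{fractionally Hamiltonian} if its edges have non-negative weights such that
the edges at each vertex have total weight exactly two and each edge-cut has weight at least two.
The construction below is a variant of the one of Bondy and Entringer~\cite{BE}.

\begin{proposition}
For every $k\ge0$, there exists a fractionally Hamiltonian cubic graph with $6(2^{k+1}-1)$ vertices
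and no cycle longer than $6(2k+1)$.
\end{proposition}

\begin{proof}
Give the edges of the two triangles of a prism weight $1/2$, and give its three other edges weight one.
These weights show that the prism is fractionally Hamiltonian.
Call one edge of weight one the \emph{anchor} and the other two the \emph{slots}.
To \emph{fill} a slot $uv$, take a new prism with anchor $u'v'$,
delete $uv$ and $u'v'$, and add the edges $uu'$ and $vv'$ with weight one.
In each of the two graphs being joined, the ends of the deleted edge are still linked by a flow of value one.
Hence, each deleted edge can be rerouted through the other graph, and all edge-cuts still have weight at least two.

Start with one prism, and fill all the available slots in each of $k$ rounds.
The prisms form a complete binary tree of depth $k$,
and every non-root prism with its descendants is attached to the rest of the graph by two edges.
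A path that enters through one of these edges and leaves through the other
passes between the two triangles of that prism an odd number of times, so it uses exactly one of the two slots.
It follows that every cycle meets at most $2k+1$ prisms.
\end{proof}

In particular, a feasible solution of the subtour relaxation of value $n$ guarantees only a cycle of logarithmic length,
even in cubic graphs.
By contrast, Hamiltonicity entered our proof only through the existence of a spanning tree with small degrees
and the feasibility of the two linear programs in Lemmas~\ref{lemma-h1} and~\ref{lemma-lp}.

\end{document}
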